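# Beyond the square-root barrier in the binary Goldbach problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E(X)$ count the even integers up to $X$ that are not sums of two primes. Hardy and Littlewood proved in 1924 that the Generalized Riemann Hypothesis implies $E(X)\ll X^{1/2+\varepsilon}$. We show that any fixed zero-free half-plane for Dirichlet $L$-functions gives an exponent strictly below $1/2$. With OpenAI's zero-free half-plane $\operatorname{Re}s>7/8$ we obtain
$$E(X)\ll_\varepsilon X^{2/5+\varepsilon}.$$
The same bound holds for differences of two primes. Both bounds are new even under the Generalized Riemann Hypothesis.

## 1. Introduction

Friedlander and Iwaniec [FI1] study how an exceptional zero of $L(s,\chi)$ governs $L(1,\chi)$. As they explain, much of the interest lies in the primes: exceptional characters solve problems, such as the twin prime problem, that the Generalized Riemann Hypothesis (GRH) is not known to reach. Their last theorem assumes, apart from one real zero, a hypothesis of the following kind.

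> **$H(\Theta)$:** no Dirichlet $L$-function has a zero with $\operatorname{Re}s>\Theta$.

OpenAI [O, Theorem 1.1] has since proved $H(7/8)$. This removes exceptional zeros and so settles the question of [FI1]. The question behind it remains (see also [FI2]): what does control of the zeros say about binary problems in primes?

The standard measure of progress is $E(X)$. The main previous bounds $E(X)\ll X^{\theta+\varepsilon}$ are as follows.

| Authors | $\theta$ | Input |
|---|---|---|
| Hardy–Littlewood [HL] | $1/2$ | GRH |
| Montgomery–Vaughan [MV1] | some $\theta<1$ | classical |
| Pintz [P] | $0.72$ | classical |
| Zhao [Z] | $0.7$ | classical |
| Pintz–Althöfer [PA], using [MPR] | $7/12$ | zero-free half-plane |
| Liu [L] | $1/2$ | zero-free half-plane |

Under GRH, Goldston [Go] replaced $X^\varepsilon$ by a power of $\log X$. To my knowledge the exponent $1/2$ has not been lowered, even under GRH.

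Let $c_q(n)$ be the Ramanujan sum and let $\mathfrak S(n)=\sum_q\mu^2(q)c_q(n)/\varphi(q)^2$. Recall that $\mathfrak S(n)\ge1$ for even $n$.

**Theorem 1.** *Let $9/10\le\Theta<1$, assume $H(\Theta)$, and put $\theta=\Theta-\frac12$. There is an absolute constant $c>0$ such that, for every $\varepsilon>0$, all but $O_{\varepsilon,\Theta}(X^{\theta+\varepsilon})$ even $n\le X$ have at least*
$$c\,\mathfrak S(n)\,\frac{n}{(\log n)^2}$$
*representations in each of the forms $n=p+p'$ and $n=p-p'$, with $p,p'$ prime and $p'\le n$.*

Since $H(7/8)$ implies $H(9/10)$, we obtain the main result.

**Corollary 2.** *For every $\varepsilon>0$ we have $E(X)\ll_\varepsilon X^{2/5+\varepsilon}$. The same bound holds for the number of positive even integers up to $X$ that are not differences of two primes.*

The preprint [O] is used only to deduce Corollary 2. The proof of Theorem 1 uses classical results alone. It gives a lower bound of the expected order, but not an asymptotic formula.

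### The method

The exponent $1/2$ comes from the bound $X^{3/4+\varepsilon}$ that GRH gives for the error in the exponential sum over primes. We do not improve any pointwise bound. Instead we construct a minorant for the primes and subtract its expected major-arc part. We then show that the remaining exponential sum has negligible $L^2$ mass on *every* set $\Omega$ of measure at most $X^{-\theta-\varepsilon}$ (Proposition 9). So the set where the sum is large can be discarded for all $n$ at once.

We split $\Omega$ into two parts. The first lies near the fractions with a sparse set of denominators, where zero-density estimates apply. On the second we prove a bilinear estimate with arbitrary coefficients (Lemma 5). This dichotomy is the main new ingredient.

Several ideas are borrowed. Classifying pairs of frequencies by the rank of a set of lattice points follows Maynard [Ma], who used it for frequency sets defined by digits. The sieve exponents $3/10$ and $2/5$, and the decomposition (4.3), come from Harman [Ha]. The major-arc model is a variant of Heath-Brown's [HB], and Lemma 7 is a relative of Gallagher's lemma [Ga].

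## 2. Notation and quoted results

Fix $0<\varepsilon<1/100$ and put $\eta=\varepsilon/100$. Let $X$ be large and $\mathcal L=\log X$. Implied constants may depend on $\varepsilon$ and $\Theta$. We write $A\lessapprox B$ if $A\ll_\delta X^\delta B$ for every $\delta>0$, and $m\sim M$ for $M\le m<2M$. Put $e(x)=e^{2\pi ix}$ and $\widehat h(\alpha)=\sum_n h(n)e(n\alpha)$.

Fix a smooth function $w$ supported in $[1,2]$, with $0\le w\le1$ and $\int w=1/2$. A *weight* is a function supported in $[X,2X]$ with total variation $\mathcal L^{O(1)}$.

We use the prime number theorem with its classical error term, the Bombieri–Vinogradov theorem, and Buchstab's asymptotic formula for integers without small prime factors [MV2, Theorem 7.11]. We also use four standard facts.

**(A) Lattice points.** If a symmetric convex body $K\subset\mathbb R^d$ contains $d$ linearly independent points of a lattice $\Gamma$, then $\#(K\cap\Gamma)\ll_d\operatorname{vol}(K)/\det\Gamma$. This follows from Minkowski's second theorem.

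**(B) Gauss sums** [MV2, Theorem 9.12]. Let $\chi\bmod q$ have conductor $r$, and put $\tau(\chi,d)=\sum_{b\bmod q}\chi(b)e(bd/q)$. Then $\tau(\chi,d)=0$ unless $(d,q)\mid q/r$, and always $|\tau(\chi,d)|\le(d,q)\sqrt r$.

**(C) Zero density** ([Mo, Theorems 12.1 and 12.2] and [J, Theorem 1]). Put
$$\kappa(u)=2u\quad(0\le u\le\tfrac15),\qquad \kappa(u)=\frac{3u}{1+u}\quad(\tfrac15<u\le\tfrac12).$$
Let $N(\sigma,U,\chi)$ count the zeros $\beta+i\gamma$ of $L(s,\chi)$ with $\beta\ge\sigma$ and $|\gamma|\le U$. For $1\le q,Q,U\le X^{O(1)}$,
$$\sum_{\chi\bmod q}N(1-u,U,\chi)\lessapprox(qU)^{\kappa(u)},\qquad
\sum_{r\le Q}\ \sideset{}{^*}\sum_{\chi\bmod r}N(1-u,U,\chi)\lessapprox(Q^2U)^{\kappa(u)}.$$
The star restricts the sum to primitive characters.

**(D) The explicit formula.** Let $\chi$ be a character modulo $q\le X$, and let $\chi_0$ be the principal character. For $2\le P\le2X$ and $|t|\le X^2$,
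$$\sum_{p\sim P}\chi(p)p^{-it}-1_{\chi=\chi_0}\int_P^{2P}\frac{y^{-it}}{\log y}\,dy
\ \lessapprox\ Z_\chi(P,t):=P^{1/2}+\sum_{\beta+i\gamma}\frac{P^\beta}{1+|\gamma-t|}.$$
Here and below, sums over zeros of $L(s,\chi)$ are restricted to $\beta\ge1/2$ and $|\gamma|\le X^3$. To obtain (D), apply Perron's formula to $-L'/L(s+it,\chi)$, truncated at height about $X$, and sum by parts. Prime powers and zeros with $\beta<1/2$ are absorbed in $P^{1/2}$. Note also that $\sum(1+|\gamma-t|)^{-1}\ll\mathcal L^2$.

## 3. Linear and bilinear sums on an arbitrary thin set

No hypothesis on zeros is needed in this section or the next.

A *block* is a pair $(q,T)$ with $q\ge1$, $T\in\{1,2,4,\dots\}$ and $qT\le X^{3/5}$. To it we attach the set
$$\mathcal B(q,T)=\bigcup_{(a,q)=1}\Big[\frac aq-\frac TX,\ \frac aq+\frac TX\Big]\subset\mathbb R/\mathbb Z,$$
which has measure at most $2qT/X$.

A measurable set $\Omega\subset\mathbb R/\mathbb Z$ is *thin* if $|\Omega|\le X^{-2/5-\varepsilon}$. Put $\omega(q,T)=|\Omega\cap\mathcal B(q,T)|$. A block is *heavy* for $\Omega$ if
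$$\omega(q,T)>qT\,X^{-1-\eta}.$$
A thin set with no heavy blocks is *light*. Removing the sets $\mathcal B(q,T)$ of all heavy blocks from a thin set leaves a light set.

**Lemma 3.** *If $\Omega$ is thin, then*
$$\sum_{(q,T)\ \mathrm{heavy}}qT\lessapprox X^{1+\eta}|\Omega|.\tag{3.1}$$
*If $\Omega$ is light, then*
$$\sum_{(q,T)}\frac{\omega(q,T)^2}{qT}\lessapprox X^{-1-\eta}|\Omega|.\tag{3.2}$$

*Proof.* It suffices to treat a fixed $T$ and a range $q\sim Q_1$. Put $Q=Q_1T\le X^{3/5}$.

Let $q\ne q'$. Arcs about reduced fractions $a/q$ and $a'/q'$ meet only if $0<\|a/q-a'/q'\|\le2T/X$. This difference is a multiple of $1/[q,q']$, and each value modulo 1 arises from at most $(q,q')$ pairs $(a,a')$. So at most $4Tqq'/X$ pairs of arcs meet, and
$$|\mathcal B(q,T)\cap\mathcal B(q',T)|\le32Q^2/X^2.$$

Let $\mathcal Q$ be the set of $q$ in our range with $\omega(q,T)\ge8|\Omega|^{1/2}Q/X$, and put $s=\sum_{q\in\mathcal Q}\omega(q,T)$. Cauchy's inequality for $\sum_{q\in\mathcal Q}1_{\mathcal B(q,T)}$ on $\Omega$ gives
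$$s^2\le|\Omega|\big(s+32(\#\mathcal Q)^2Q^2/X^2\big)\le|\Omega|s+\tfrac12s^2.$$
Hence $s\le2|\Omega|$. Every heavy block has $q\in\mathcal Q$, so (3.1) follows.

If $\Omega$ is light, the moduli in $\mathcal Q$ contribute at most $X^{-1-\eta}s$ to (3.2). Distinct fractions with denominators $q\sim Q_1$ are at least $(2Q_1)^{-2}$ apart. So each point lies in $O(1+Q_1^2T/X)=O(X^{1/5})$ of our sets $\mathcal B(q,T)$. The moduli outside $\mathcal Q$ therefore contribute
$$\ll\frac{|\Omega|^{1/2}}X\cdot X^{1/5}|\Omega|\le X^{-1-\varepsilon/2}|\Omega|.\qquad\square$$

Call a sequence $h$, depending on $X$, *admissible* if
$$\int_\Omega|\widehat h(\alpha)|\,d\alpha\lessapprox X^{(1-\eta)/2}|\Omega|^{1/2}\quad\text{uniformly for light }\Omega.\tag{3.3}$$
Sums and integrals of uniformly admissible sequences are admissible if the coefficients have total mass $\lessapprox1$. By Parseval's identity, a bounded sequence supported on $O(X^{9/10})$ integers is admissible.

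**Lemma 4 (Type I).** *If the $V_d$ are weights, then $h(n)=\sum_{d\mid n,\ d\le X^{2/3}}V_d(n)$ is admissible.*

*Proof.* Put $L=X^{2/3}$. Partial summation gives
$$\widehat h(\alpha)\lessapprox\sum_{d\le L}\min(X/d,\|d\alpha\|^{-1}).$$
By Dirichlet's theorem, write $\alpha=a/q+\xi$ with $(a,q)=1$, $q\le2L$ and $|\xi|\le1/(2Lq)$. Let $T$ be the least power of two with $T\ge\max(1,X|\xi|)$.

If $q\nmid d$ then $\|d\alpha\|\ge\frac12\|da/q\|$, and these $d$ contribute $\lessapprox L$. If $q\mid d$ then $\|d\alpha\|=d|\xi|$, and these $d$ contribute $\lessapprox X/(qT)$. The latter is smaller than $L$ unless $(q,T)$ is a block. Hence for light $\Omega$,
$$\int_\Omega|\widehat h|^2\lessapprox X^{4/3}|\Omega|+\sum_{(q,T)}\frac{X^2\omega(q,T)}{(qT)^2}\lessapprox X^{14/15}+X^{1-\eta}.$$
Cauchy's inequality gives (3.3). $\square$

**Lemma 5 (Type II).** *Let $X^{3/10-3\eta}\le M\le X^{2/5+3\eta}$ and $|a_m|,|b_k|\le1$. Then*
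$$h(n)=w(n/X)\sum_{mk=n,\ m\sim M}a_mb_k$$
*is admissible.*

*Proof.* Let $\Omega$ be light and put $N=X/M$. We may restrict to $k\le2N$ and then remove $w$ by Mellin inversion. So it suffices to bound
$$\Sigma=\sum_{k\le2N}\Big|\int_\Omega c(\alpha)\sum_{m\sim M}a_me(mk\alpha)\,d\alpha\Big|$$
for any measurable $c$ with $|c(\alpha)|\le1$.

Apply Cauchy's inequality. Insert a majorant $\psi(k/N)$, where $\psi\ge0$ is a Schwartz function with $\psi\ge1$ on $[0,2]$ and Fourier transform supported in $[-1,1]$. Poisson summation in $k$ gives
$$\Sigma^2\ll N^2\iint_{\Omega^2}\mathcal N(\alpha,\alpha')\,d\alpha\,d\alpha',$$
where
$$\mathcal N(\alpha,\alpha')=\#\{m,m'\sim M:\|m\alpha-m'\alpha'\|\le1/N\}.$$
It remains to prove
$$\iint_{\Omega^2}\mathcal N\lessapprox M^2X^{-1-\eta}|\Omega|.\tag{3.4}$$

Each pair counted by $\mathcal N$ gives an integer point of
$$K=\{(x,y,v)\in\mathbb R^3:\ |x|,|y|\le2M,\ |x\alpha-y\alpha'-v|\le1/N\}.$$
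We classify the pairs $(\alpha,\alpha')$ with $\mathcal N\ge1$ by the dimension of the span of $K\cap\mathbb Z^3$.

*Dimension three.* By (A), $\mathcal N\ll M^2/N=M^3/X$. These pairs contribute $\ll M^3|\Omega|^2/X$. This is acceptable because $M|\Omega|\le X^{3\eta-\varepsilon}$.

*Dimension two.* Take independent integer points $(x_i,y_i,v_i)\in K$, $i=1,2$. Suppose that $x_1y_2=x_2y_1$. Then the integers $x_1v_2-x_2v_1$ and $y_1v_2-y_2v_1$ are $O(M/N)=o(1)$, so they vanish. This contradicts independence. The span is therefore a plane
$$qv=ax-a'y,\qquad q\ge1,\quad\gcd(a,a',q)=1.$$

Put $\xi=\alpha-a/q$ and $\xi'=\alpha'-a'/q$. Let $T$ be the least power of two with $T\ge\max(1,X|\xi|,X|\xi'|)$. The integer points of $K$ project injectively into the lattice $\{(x,y):ax\equiv a'y\bmod q\}$, which has determinant $q$. Their images span $\mathbb R^2$ and lie in the region
$$|x|,|y|\le2M,\qquad|x\xi-y\xi'|\le1/N,$$
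which has area $O(M^2/T)$. By (A), $\mathcal N\ll M^2/(qT)$.

Pairs with $qT>X^{3/5}$ contribute $\ll M^2X^{-3/5}|\Omega|^2\le M^2X^{-1-\varepsilon}|\Omega|$. For the other pairs, let $q_1,q_2$ be the reduced denominators of $a/q$ and $a'/q$. Then $q=[q_1,q_2]$, $\alpha\in\mathcal B(q_1,T)$ and $\alpha'\in\mathcal B(q_2,T)$. Their contribution is
$$\ll M^2\sum_T\sum_{q_1,q_2}\frac{\omega(q_1,T)\,\omega(q_2,T)}{[q_1,q_2]\,T}
\le M^2\sum_{(q_1,T)}\frac{\omega(q_1,T)^2}{q_1T}\sum_{q_2\le X}\frac{(q_1,q_2)}{q_2}.$$
The last sum is $\lessapprox1$, so (3.2) gives the bound in (3.4).

*Dimension one.* For $1\le H\le2M$ put
$$I(H)=\iint_{\Omega^2}\#\{1\le x,y\le H:\|x\alpha-y\alpha'\|\le H/X\}\,d\alpha\,d\alpha'.$$
Let $G(j)=\int_\Omega e(j\alpha)\,d\alpha$. Majorize the condition by a Fejér kernel of length $\lfloor X/(4H)\rfloor$. Cauchy's inequality, the divisor bound and Parseval's identity then give
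$$\begin{aligned}
I(H)&\ll\frac HX\sum_{|k|\le X/H}\Big|\sum_{x\le H}G(kx)\Big|^2\\
&\lessapprox\frac{H^3|\Omega|^2}X+\frac{H^2}X\sum_{0<|j|\le X}|G(j)|^2\ll\frac{H^2|\Omega|}X.
\end{aligned}$$
In the last step we used $H|\Omega|\le1$.

Now consider the pairs of dimension one with $\mathcal N\sim L$, where $L\le2M$ is a power of two. The points counted by $\mathcal N$ are positive multiples of one integer vector $(x,y,v)$ with $x,y\ge1$. One of the multipliers is at least $L$. Hence $x,y\le2M/L$ and $\|x\alpha-y\alpha'\|\le M/(LX)$. These pairs contribute
$$\ll L\min\big(|\Omega|^2,I(2M/L)\big)\le L\,|\Omega|\,I(2M/L)^{1/2}\lessapprox\frac{M^2|\Omega|}X\cdot\frac{(X|\Omega|)^{1/2}}M.$$
The last factor is at most $X^{3\eta-\varepsilon/2}$. Summing over $L$ completes the proof of (3.4). $\square$

## 4. A minorant for the primes

Let $z$ be the least power of two with $z\ge(2X)^{1/10}$. An integer is *rough* if all its prime factors are at least $z$. Let $\pi_P$ be the indicator function of the primes $p\sim P$, and let $*$ denote multiplicative convolution.

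**Lemma 6.** *There is a real sequence*
$$\rho=\sum_{\mathbf P}b_{\mathbf P}\,\pi_{P_1}*\dots*\pi_{P_k},\qquad b_{\mathbf P}\ll1,\tag{4.1}$$
*where $\mathbf P=(P_1,\dots,P_k)$ runs over tuples of at most ten powers of two with $z\le P_i\le2X$ and $P_1\cdots P_k\asymp X$, with the following properties.*

1. *$\rho(n)\le1$ if $n$ is prime, and $\rho(n)\le0$ otherwise.*
2. *The sequence $\rho_w(n)=\rho(n)w(n/X)$ satisfies $\sum_n\rho_w(n)\ge X/(7\mathcal L)$.*
3. *$\rho_w$ is admissible.*

*Proof.* **Construction.** If $p\sim P$ with $P$ a power of two, put $\ell(p)=\log P/\mathcal L$. Extend $\ell$ additively to all integers. A *triangle* is a product $p_1p_2p_3$ of distinct primes $p_i\ge z$ with $\ell(p_ip_j)<3/10$ for all $i\ne j$. For squarefree rough $d$ define
$$\lambda(d)=\mu(d)1_{\ell(d)<3/10}+\tfrac12\mu(d)1_{2/5<\ell(d)<3/5}-1_{d\text{ is a triangle}},$$
and put $\lambda(d)=0$ for other $d$. Then $\lambda$ is supported on $d\ll X^{3/5}$. Let $g=\lambda*1_{\rm rough}$. Thus $g(n)=\sum_{d\mid n}\lambda(d)$ for rough $n$, and $g(n)=0$ otherwise.

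Call a rough integer *factorable* if it has a divisor $d$ with $3/10-\eta\le\ell(d)\le2/5+\eta$. Let $n=p_1\cdots p_k\in[X,2X]$ be squarefree and rough, with $p_i\sim P_i$ and the $P_i$ powers of two. Both $g(n)$ and the factorability of $n$ depend only on $\mathbf P$. For each ordered tuple $\mathbf P$ arising from a non-factorable $n$ of this kind, put $b_{\mathbf P}=g(n)/k!$. Put $b_{\mathbf P}=0$ for all other tuples. This defines $\rho$.

**Proof of (1).** Let $n=p_1\cdots p_k\in[X,2X]$ be squarefree, rough and not factorable. Put $t_i=\log p_i/\log n$, ordered so that $1/10\le t_1\le\dots\le t_k$. Then $\sum t_i=1$.

Each subsum of the $t_i$ differs from the corresponding $\ell(d)$ by $O(1/\mathcal L)$. So no subsum is within $\eta/2$ of $[3/10,2/5]$. Taking complements, none is within $\eta/2$ of $[3/5,7/10]$. We may therefore evaluate $\lambda(d)$, for $d\mid n$, using subsums in place of $\ell(d)$.

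Call $S\subset\{1,\dots,k\}$ *small*, *middle* or *large* according as its subsum is below $3/10$, in $(2/5,3/5)$, or above $7/10$. Small sets have at most two elements, and the large sets are their complements. Put $s=\sum_{S\text{ small}}(-1)^{|S|}$. Since $\sum_S(-1)^{|S|}=0$, the corresponding sum over middle sets is $-s-(-1)^ks$. If $\Delta(n)$ is the number of triangles dividing $n$, it follows that
$$g(n)=1_{k\text{ odd}}\cdot s-\Delta(n).$$
Thus $g(n)=1$ for $k=1$, and $g(n)=-\Delta(n)$ for even $k$.

Let $k\ge3$ be odd. Form the graph whose vertices are the small singletons and whose edges are the small pairs. Since $t_1\le1/3$, the index 1 is a vertex. Let $I$ count the other vertices not adjacent to 1, and let $J$ count the edges not containing 1. Then
$$s=1-\#\text{vertices}+\#\text{edges}=J-I.$$
Every edge not containing 1 forms a triangle with 1, because $t_1$ is minimal. So $J\le\Delta(n)$ and $g(n)\le0$. Hence $b_{\mathbf P}\le0$ whenever $k\ge2$, which proves (1).

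**Proof of (2).** If $k=3$, then $t_3\ge1/3$ and $J=\Delta(n)=0$. So $g(n)=0$, except that $g(n)=-1$ when
$$t_1\le t_2<\tfrac3{10},\qquad t_1+t_2>\tfrac25.\tag{4.2}$$

Let $k\ge5$ be odd. If $t_1+t_3>2/5$, then also $t_2+t_4>2/5$ and $t_5>1/5$, which is impossible. So $t_1+t_3<3/10$, and hence $t_3<1/5$. Then $t_2+t_3<2/5$, which forces $t_2+t_3<3/10$. Thus $J\ge1$ and $\Delta(n)\ge1$.

A vertex $j$ counted by $I$ has $j\ge4$ and $t_j>1/5$. Also $t_1+t_2+t_3\ge3/10$, so this sum exceeds $2/5$. Hence $I\le2$, and $g(n)\ge-1-\Delta(n)\ge-2\Delta(n)$.

So every composite $n$ under consideration has $g(n)\ge-2\Delta(n)$, except for the products of three primes satisfying (4.2). We now sum against $w(n/X)$, in units of $X/(2\mathcal L)$ and up to $o(1)$.

The primes contribute 1. The integers satisfying (4.2) have total weight at most
$$\iint_{(4.2)}\frac{dt_1\,dt_2}{t_1t_2(1-t_1-t_2)}\le\frac{0.01}{0.018}=\frac59.$$
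Indeed, the region has vertices $(0.2,0.2)$, $(0.1,0.3)$, $(0.3,0.3)$ and area $0.01$. The denominator is log-concave, so its minimum is attained at a vertex.

To sum $\Delta(n)$ over non-factorable $n$, write the exponents of the three primes of a triangle as $(1+y_i)/10$. Then $y_i\ge0$, $y_i+y_j<1$ and $y_1+y_2+y_3>1$. This is the tetrahedron whose vertices are the three unit vectors and $(\frac12,\frac12,\frac12)$. Its volume is $1/12$, and $\prod(1+y_i)\ge2$ on it. The cofactor of the triangle is rough and exceeds $X^{1/2}$. Buchstab's function is at most 1, so such cofactors have density at most $(10+o(1))/\mathcal L$. The sum of $\Delta(n)$ is therefore at most
$$\frac{10}{3!}\iiint\frac{dy_1\,dy_2\,dy_3}{\prod(1+y_i)}\le\frac{10}{6\cdot12\cdot2}=\frac5{72}.$$
Since $1-\frac59-\frac5{36}=\frac{11}{36}>\frac27$, assertion (2) follows.

**Proof of (3).** There are $O(X^{9/10})$ rough integers in $[X,2X]$ that are not squarefree. Up to a bounded sequence on these integers, $g-\rho$ agrees on $[X,2X]$ with a sum like (4.1) over factorable tuples. In each term, group the primes that make up the divisor witnessing factorability. Lemma 5 then shows that $(g-\rho)(n)w(n/X)$ is admissible.

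It remains to treat $g$. Put $Y=X^{3/5+\eta}$, and let $P^-(m)$ be the least prime factor of $m$. Let $v$ run over squarefree integers whose prime factors are all below $z$. Then $g(n)=\sum_{dv\mid n}\lambda(d)\mu(v)$.

If $dv>Y$, multiply the primes of $v$ into $d$ in decreasing order, stopping when the product first exceeds $Y$. Summing the Möbius function over the unused primes gives
$$g(n)=\sum_{\substack{dv\mid n\\ dv\le Y}}\lambda(d)\mu(v)
+\sum_{\substack{dvm=n,\ v>1\\ dv/P^-(v)\le Y<dv}}\lambda(d)\mu(v)\,1_{P^-(m)\ge P^-(v)}.\tag{4.3}$$
Lemma 4 applies to the first sum. In the second, $Y<dv\le Yz$, so $X^{3/10-\eta}\ll m\ll X^{2/5-\eta}$ when $n\in[X,2X]$. We separate the variables by the identity
$$1_{x\ge y}=\int_0^1e(t(x-y))\sum_{0\le j\le X}e(-jt)\,dt\qquad(x,y\in\mathbb Z\cap[1,X]),$$
whose kernel has $L^1$ norm $O(\mathcal L)$. The product $dv$ determines $d$ and $v$, so the resulting coefficients are bounded. Lemma 5 applies to each dyadic range of $m$. $\square$

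## 5. The model and the heavy blocks

From now on assume $H(\Theta)$. Regard sequences as measures on $(0,\infty)$, write $\delta_d$ for the unit mass at $d$, and put $\pi_P^\circ=1_{[P,2P)}(y)\,dy/\log y$.

Fix $q\le X$, with principal character $\chi_0$. In (4.1), split each $\pi_{P_i}$ according to whether the prime divides $q$. At most ten primes $p\ge z$ divide $q$, so
$$\rho=\sum_jb_j\,\delta_{d_j}*\mathop{\ast}_{P\in\mathcal P_j}(\chi_0\pi_P).\tag{5.1}$$
There are $\mathcal L^{O(1)}$ terms, and $b_j\ll1$. Each $\mathcal P_j$ is a list of at most ten numbers $P\ge z$ whose product is $\asymp X/d_j$. Terms with an empty list contribute $\mathcal L^{O(1)}$ to $\widehat{\rho_w}$, and we omit them from the sums over $j$ below.

Define $W_q$ by
$$W_q(x)\,dx=w(x/X)\sum_jb_j\,c_q(d_j)\,\delta_{d_j}*\mathop{\ast}_{P\in\mathcal P_j}\pi_P^\circ.$$
Each convolution here has a density of total variation $O(1/d_j)$, and $|c_q(d_j)|\le d_j$. So $W_q$ is a weight, uniformly in $q$. If $q<z$, then every $d_j$ equals 1. Together with the prime number theorem, this gives
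$$W_q=\mu(q)W_1\quad(q<z),\qquad\int W_1=\sum_n\rho_w(n)+O(X\mathcal L^{-2}).\tag{5.2}$$

Put $D=X^{1/3}$ and define
$$\rho^\sharp(n)=\sum_{q\le D}\frac{c_q(n)}{\varphi(q)}W_q(n),\qquad f=\rho_w-\rho^\sharp.$$
Since $c_q(n)=\sum_{d\mid(q,n)}d\,\mu(q/d)$, we have
$$\rho^\sharp(n)=\sum_{d\mid n,\ d\le D}V_d(n),\qquad V_d=\sum_{q\le D,\ d\mid q}\frac{d\,\mu(q/d)}{\varphi(q)}W_q.\tag{5.3}$$
The $V_d$ are weights. Hence $f$ is real, supported in $[X,2X]$, and satisfies $f(n)\lessapprox1$. By Lemmas 4 and 6, $f$ is admissible.

For a compactly supported complex measure $\nu$ on $(0,\infty)$, write $\mathcal M\nu(t)=\int x^{-it}\,d\nu(x)$.

**Lemma 7.** *For $T\ge1$,*
$$\int_{|\xi|\le T/X}\Big|\int w(x/X)e(\xi x)\,d\nu(x)\Big|^2d\xi\ll\frac1X\int_{\mathbb R}\frac{|\mathcal M\nu(t)|^2}{1+t^2/T^2}\,dt.$$

*Proof.* Let $\phi\in L^2[-T/X,T/X]$ have norm 1, and put $F(x)=w(x/X)\int\phi(\xi)e(\xi x)\,d\xi$. By Plancherel's theorem, $\|F\|_2\ll1$ and $\|F'\|_2\ll T/X$. Plancherel's theorem in the variable $\log x$ now gives
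$$F(x)=\int v(t)x^{-it}\,dt,\qquad\int|v(t)|^2(1+t^2/T^2)\,dt\ll1/X.$$
Apply Cauchy's inequality to $\int F\,d\nu=\int v(t)\mathcal M\nu(t)\,dt$ and take the supremum over $\phi$. $\square$

**Lemma 8.** *For every block $(q,T)$,*
$$\int_{\mathcal B(q,T)}|\widehat f|^2\lessapprox qTX^{1/3}+\frac{X^{1-(1-\Theta)/5}}q+\sum_{r\mid q}\ \sideset{}{^*}\sum_{\chi\bmod r}\ \sum_{\beta+i\gamma}\frac{(rX/q)^{2\beta-1}}{1+|\gamma|/T}.\tag{5.4}$$

*Proof.* Let $\alpha=a/q+\xi$ with $(a,q)=1$ and $|\xi|\le T/X$. Put
$$m_q(\xi)=\frac1{\varphi(q)}\int W_q(x)e(\xi x)\,dx.$$

*The model.* We have
$$\widehat{\rho^\sharp}(\alpha)=\sum_{q'\le D}\frac1{\varphi(q')}\sum_{\substack{a'\bmod q'\\(a',q')=1}}\ \sum_nW_{q'}(n)\,e\big(n(\alpha-a'/q')\big).$$
The innermost sum is $\lessapprox\|\alpha-a'/q'\|^{-1}$. Consider the fractions $a'/q'\not\equiv a/q\pmod 1$ with $q'\sim D'$. They are $(2D')^{-2}$-separated. Since $qTD\le X^{14/15}$, each is at distance $\gg1/(qD')$ from $\alpha$. So they contribute $\lessapprox q+D'$.

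If $q\le D$, the fraction $a/q$ contributes $m_q(\xi)+O(\mathcal L^{O(1)})$, by partial summation. If $q>D$, then $m_q(\xi)\lessapprox X^{2/3}$. In both cases
$$\widehat{\rho^\sharp}(\alpha)-m_q(\xi)\lessapprox X^{2/3}.\tag{5.5}$$

*Expansion in characters.* For $(n,q)=1$ we have
$$e(adn/q)=\frac1{\varphi(q)}\sum_{\chi\bmod q}\tau(\bar\chi,d)\chi(an).$$
So (5.1) gives
$$\widehat{\rho_w}(\alpha)=m_q(\xi)+\frac1{\varphi(q)}\sum_\chi\chi(a)\int w(x/X)e(\xi x)\,d\nu_\chi(x)+O(\mathcal L^{O(1)}),$$
where
$$\nu_\chi=\sum_jb_j\,\tau(\bar\chi,d_j)\,\delta_{d_j}*\Big(\mathop{\ast}_{P\in\mathcal P_j}(\chi\pi_P)-1_{\chi=\chi_0}\mathop{\ast}_{P\in\mathcal P_j}\pi_P^\circ\Big).$$
By (5.5), orthogonality in $a$, and Lemma 7,
$$\int_{\mathcal B(q,T)}|\widehat f|^2\lessapprox qTX^{1/3}+\frac1{qX}\sum_{\chi\bmod q}\int_{\mathbb R}\frac{|\mathcal M\nu_\chi(t)|^2}{1+t^2/T^2}\,dt.\tag{5.6}$$
By (B) we have the trivial bound $\mathcal M\nu_\chi(t)\lessapprox q^{1/2}X$. So the range $|t|>X^2$ contributes $\lessapprox qT^2/X\le qT$.

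*The range $|t|\le X^2$.* Apply (D) to each factor in the $j$th term of $\mathcal M\nu_\chi$, and expand the product. Put $Y_j=\prod_{P\in\mathcal P_j}P$. The inequality $\prod_iP_i^{\beta_i}\le\sum_iY_j^{\beta_i}$ and the bound $\sum(1+|\gamma-t|)^{-1}\ll\mathcal L^2$ show that the product of the error terms is $\lessapprox Z_\chi(Y_j,t)$. By Cauchy's inequality,
$$Z_\chi(Y_j,t)^2\lessapprox Y_j+\sum_{\beta+i\gamma}\frac{Y_j^{2\beta}}{1+|\gamma-t|}.$$
Let $r$ be the conductor of $\chi$. By (B), only terms with $(d_j,q)\le q/r$ occur. For these, and for $1/2\le\beta\le1$,
$$|\tau(\bar\chi,d_j)|^2\,Y_j^{2\beta}\ll r\,(d_j,q)^{2-2\beta}X^{2\beta}\le qX\,(rX/q)^{2\beta-1}.$$

When $\chi=\chi_0$, the product of the main terms cancels, but mixed products remain. Each main term is $\ll P/(1+|t|)$. By $H(\Theta)$, each error term is $\lessapprox P^\Theta\le Pz^{\Theta-1}$. So the mixed products contribute $\lessapprox Xz^{\Theta-1}/(1+|t|)$ to $\mathcal M\nu_{\chi_0}(t)$. Altogether,
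$$\frac{|\mathcal M\nu_\chi(t)|^2}{qX}\lessapprox1+\sum_{\beta+i\gamma}\frac{(rX/q)^{2\beta-1}}{1+|\gamma-t|}+1_{\chi=\chi_0}\frac{Xz^{2\Theta-2}}{q(1+|t|)^2}.$$
Splitting at $|t|=|\gamma|/2$ shows that
$$\int_{|t|\le X^2}\frac{dt}{(1+|\gamma-t|)(1+t^2/T^2)}\lessapprox\frac1{1+|\gamma|/T}.$$
Substituting these bounds into (5.6) proves the lemma. $\square$

**Proposition 9.** *There is $\delta=\delta(\varepsilon,\Theta)>0$ such that*
$$\int_\Omega|\widehat f(\alpha)|^2\,d\alpha\ll X^{1-\delta}$$
*for every measurable set $\Omega$ with $|\Omega|\le X^{-\theta-\varepsilon}$.*

*Proof.* Since $\theta\ge2/5$, the set $\Omega$ is thin. By (3.1), for large $X$,
$$\sum_{(q,T)\ \mathrm{heavy}}qT\le R:=X^{1-\theta-\varepsilon/2}.$$
Sum (5.4) over the heavy blocks. The first two terms contribute $\lessapprox X^{14/15}+X^{1-(1-\Theta)/5}$.

For the third term, fix $T$ and a range $q\sim Q_1$, and put $Q=Q_1T$. There are at most $R/Q$ heavy blocks in this range. Split the zeros into strips of width $1/\mathcal L$ in $\beta$, and dyadically in $\max(T,|\gamma|)$. Up to factors $\mathcal L^{O(1)}$, it suffices to bound $X^{1-2u}\,\Sigma(u,U)$ for $1-\Theta\le u\le1/2$ and $T\le U\le2X^3$, where
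$$\Sigma(u,U)=\frac TU\sum_{\substack{q\sim Q_1\\(q,T)\ \mathrm{heavy}}}\ \sum_{r\mid q}\Big(\frac rq\Big)^{1-2u}\sideset{}{^*}\sum_{\chi\bmod r}N(1-u,U,\chi).$$

Write $\kappa=\kappa(u)$, and note that $u\le\kappa\le1$. The first estimate in (C) gives
$$\Sigma(u,U)\lessapprox\frac TU\cdot\frac RQ\,(Q_1U)^\kappa\le RQ^{\kappa-1}.$$
Alternatively, drop the condition that the block is heavy and sum over $q$ first. The second estimate in (C) then gives
$$\Sigma(u,U)\lessapprox\frac TU\max_{1\le r_0\le2Q_1}\Big(\frac{Q_1}{r_0}\Big)^{2u}(r_0^2U)^\kappa\ll Q^{2\kappa}.$$
Take the geometric mean of these bounds with exponents $2\kappa/(1+\kappa)$ and $(1-\kappa)/(1+\kappa)$. This eliminates $Q$:
$$\Sigma(u,U)\lessapprox R^{2\kappa/(1+\kappa)}.$$

For $1-\Theta\le u\le1/5$ we have
$$\frac{2\kappa}{1+\kappa}=\frac{4u}{1+2u}\le\frac{4u}{3-2\Theta}=\frac{2u}{1-\theta}.$$
For $u>1/5$ we have
$$\frac{2\kappa}{1+\kappa}=\frac{6u}{1+4u}\le\frac{10u}3\le\frac{2u}{1-\theta}.$$
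In both cases $X^{1-2u}\Sigma(u,U)\lessapprox X^{1-u\varepsilon}\le X^{1-(1-\Theta)\varepsilon}$.

So the integral of $|\widehat f|^2$ over all heavy blocks is smaller than $X$ by a fixed power. The rest of $\Omega$ is light, and $f$ is admissible. Using Cauchy's inequality on the heavy part, we find $\delta>0$ such that
$$\int_\Omega|\widehat f|\ll X^{1/2-\delta}|\Omega|^{1/2}\quad\text{whenever }|\Omega|\le X^{-\theta-\varepsilon}.$$
Apply this to the subsets $\Omega_V=\{\alpha\in\Omega:|\widehat f(\alpha)|\sim V\}$, for $V=1,2,4,\dots$. It gives $V^2|\Omega_V|\ll X^{1-2\delta}$. Only $O(\mathcal L)$ of these sets are nonempty, and the set where $|\widehat f|<1$ contributes at most 1. $\square$

## 6. Proof of Theorem 1

Let $\vartheta(m)=\log m$ if $m\le8X$ is prime, and $\vartheta(m)=0$ otherwise. For even $n\in[3X,6X]$ and either choice of sign, put
$$r_\pm(n)=\sum_k\rho_w(k)\,\vartheta(n\mp k).$$
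By Lemma 6(1), the number of representations $n=p\pm p'$ with $X\le p'\le2X$ is at least $r_\pm(n)/\log(8X)$. We insert $\rho_w=\rho^\sharp+f$.

**The contribution of $\rho^\sharp$.** By (5.3), partial summation and the Bombieri–Vinogradov theorem, we have, uniformly in $n$,
$$\sum_k\rho^\sharp(k)\vartheta(n\mp k)=\sum_{\substack{d\le D\\(d,n)=1}}\frac1{\varphi(d)}\int V_d+O(X\mathcal L^{-2}).$$
Moduli with $(d,n)>1$ contribute nothing, because $n\mp k\ge X>D$. Checking at prime powers $q$ shows that
$$\sum_{\substack{d\mid q\\(d,n)=1}}\frac{d\,\mu(q/d)}{\varphi(d)}=\frac{\mu(q)c_q(n)}{\varphi(q)}.$$
The main term is therefore
$$\sum_{q\le D}\frac{\mu(q)c_q(n)}{\varphi(q)^2}\int W_q.$$
We have $|c_q(n)|\le(q,n)$ and $\sum_{q\ge z}(q,n)/\varphi(q)^2\lessapprox1/z$. So (5.2) and Lemma 6(2) give, for large $X$,
$$\sum_k\rho^\sharp(k)\vartheta(n\mp k)=\mathfrak S(n)\int W_1+O(X\mathcal L^{-2})\ge\frac{\mathfrak S(n)X}{8\mathcal L}.\tag{6.1}$$

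**The contribution of $f$.** This equals
$$\int_0^1\widehat f(\pm\alpha)\,\widehat\vartheta(\alpha)\,e(-n\alpha)\,d\alpha.$$
Let
$$\Omega=\{\alpha:|\widehat f(\alpha)|>X^{(1+\theta)/2+\varepsilon}\}.$$
This set is symmetric, because $f$ is real. Since $\sum|f(k)|^2\lessapprox X$, Parseval's identity gives $|\Omega|\le X^{-\theta-\varepsilon}$ for large $X$. By Proposition 9 and Cauchy's inequality, the integral over $\Omega$ is
$$\ll(X^{1-\delta})^{1/2}(X\mathcal L)^{1/2}\ll X\mathcal L^{-2}\tag{6.2}$$
for every $n$.

Let $I_\pm(n)$ be the integral over the complement of $\Omega$. By Bessel's inequality,
$$\sum_n|I_\pm(n)|^2\le X^{1+\theta+2\varepsilon}\int_0^1|\widehat\vartheta|^2\ll X^{2+\theta+2\varepsilon}\mathcal L.$$
So $|I_\pm(n)|\le X\mathcal L^{-2}$ for all but $O(X^{\theta+3\varepsilon})$ integers $n$.

For every other even $n\in[3X,6X]$, (6.1) and (6.2) give $r_\pm(n)\ge\mathfrak S(n)X/(9\mathcal L)$ once $X$ is large. This yields the required number of representations, with an absolute constant. Summing over dyadic ranges of $n$ and renaming $\varepsilon$ proves Theorem 1, and with it Corollary 2. $\blacksquare$
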